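\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\tF}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\rel}{\mathrm{rel}}

\title[Symmetry groups of handlebody-knots]
{Finiteness properties of the symmetry groups of handlebody-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the genera in which the symmetry group of a handlebody-knot in
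the 3-sphere must be finitely presented. It is finitely presented whenever the
genus is at most two, while in every genus at least three it can fail to be
finitely generated. We also construct, for every $n\geqslant 1$, a
handlebody-knot whose symmetry group is of type $\tF_{n-1}$ but not $\tF_n$,
and, for every $g\geqslant 4$, a genus $g$ Heegaard splitting of a closed
3-manifold whose Goeritz group is not finitely generated.
\end{abstract}

\vspace{1em}
\begin{small}
\hspace{2em}\textbf{2020 Mathematics Subject Classification}: 57K20; 20F65, 57K10, 57K30.

\hspace{2em}\textbf{Keywords}: handlebody-knot, mapping class group, Goeritz group, finiteness properties.
\end{small}

\section*{Introduction}

A {\it handlebody-knot} $(S^3,V)$ is a handlebody $V$ embedded in the 3-sphere.
Its {\it symmetry group} $\MCG(S^3,V)$ consists of the isotopy classes of
self-homeomorphisms of the pair. In genus one this is the symmetry group of a
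knot. When the exterior $E(V)$ is also a handlebody, $(S^3,V)$ is called
{\it trivial}, and the orientation-preserving symmetries form the Goeritz group
of a Heegaard splitting of $S^3$. We call $(S^3,V)$ {\it reducible} if some
2-sphere meets $V$ in exactly one essential disk, and {\it atoroidal} if $E(V)$
contains no essential torus.

Koda \cite{Kod15} raised the problem of deciding when such groups are finitely
presented. He proved that they are for spatial graphs and for reducible
handlebody-knots of genus two, building on the work of Akbas \cite{Akb08} and
Cho \cite{Cho08} on the trivial one. He expected the same for the irreducible
handlebody-knots of genus two. Funayoshi-Koda \cite{FK20} later showed that a
non-trivial atoroidal handlebody-knot of genus two has finite symmetry group,
which left the toroidal ones.

In higher genus, attention has centered on trivial handlebody-knots, for which
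Powell's conjecture predicts a finite generating set. It was verified in genus
three by Freedman-Scharlemann \cite{FS18}, and a recent preprint of Iguchi
\cite{Igu26} gives a proof in all genera. Whether the symmetry group of an
arbitrary handlebody-knot is finitely generated is asked in Koda-Ozawa-Wang
\cite[Question 1.1]{KOW25}; see also Wang \cite{Wan26}. The corresponding
question for Goeritz groups of arbitrary Heegaard splittings goes back to
Minsky \cite{Gor07}, and is listed as open in Elzenaar \cite{Elz26}.

We answer both questions in the negative, and we find the exact range of genera
in which Koda's theorem extends. Our main result, Theorem \ref{thm:main}, says
that {\it all handlebody-knots of genus $g$ have finitely presented symmetry
groups if and only if $g\leqslant 2$, and that the same holds with ``finitely
generated'' in place of ``finitely presented''.}

\vspace{1em}

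Section \ref{sec:prelim} reduces the problem to one about mapping classes of
the surface $\partial V$. In Section \ref{sec:two} we confirm Koda's
expectation for genus two (Theorem \ref{thm:two}), by combining Johannson's
theory with the Seifert form. Section \ref{sec:irreducible} contains the main
construction. For each $n\geqslant 1$ it gives irreducible handlebody-knots
whose symmetry groups are of type $\tF_{n-1}$ but not $\FP_n$
(Theorem \ref{thm:length}). The case $n=1$ occurs in every genus
$g\geqslant 3$. Product regions were used to produce large Goeritz groups by
Iguchi-Koda \cite{IK20}. Here the handlebody imposes one linear condition on
the mapping classes of the product regions, and this condition cuts out a
Stallings-Bieri group.

In Section \ref{sec:reducible} we show that reducibility does not help in
higher genus: for every $g\geqslant 3$ there is a reducible, atoroidal
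handlebody-knot of genus $g$ whose symmetry group is finitely generated but not
finitely presented (Theorem \ref{thm:reducible}). Finite generation is due to
Scharlemann \cite{Sch13}. Our detection of second homology by commuting pairs
is in the spirit of the work of Day-Putman \cite{DP12} on automorphisms of free
groups. In Section \ref{sec:goeritz} we find, in every genus $g\geqslant 4$, a
Heegaard splitting of a closed 3-manifold and an atoroidal handlebody-knot
whose groups are not finitely generated (Theorems \ref{thm:goeritz} and
\ref{thm:atoroidal}). The symmetries used in the last two sections are the
eyeglass twists of \cite{FS18}. We do not decide whether the trivial
handlebody-knots of genus at least three have finitely presented symmetry
groups.

\begin{notation}
All spaces and maps are piecewise linear, and 3-manifolds are compact and
oriented. We write $N(\cdot)$ for a regular neighborhood and $E(\cdot)$ for an
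exterior. A {\it curve} is an essential simple closed curve in a surface, and
$T_c$ is the right-handed Dehn twist about $c$. A {\it multitwist} is a product
of powers of twists about disjoint, pairwise non-isotopic curves. For a compact
oriented surface $S$, the group $\Mod(S)$ consists of the orientation-preserving
mapping classes relative to $\partial S$, and $\PMod(S)$ is its quotient by the
twists about the boundary components. For standard facts on these groups,
including the Birman exact sequence, see Farb-Margalit \cite{FM12}.
\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Finiteness properties of groups}

A group is of {\it type $\tF_n$} if it has a classifying space with finite
$n$-skeleton, and of {\it type $\tF_\infty$} if this holds for all $n$. Type
$\tF_n$ implies its homological analogue, type $\FP_n$. Both $\tF_1$ and
$\FP_1$ mean finitely generated, and $\tF_2$ means finitely presented. The
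second rational homology of a group of type $\FP_2$ is finite-dimensional.
Virtually polycyclic groups are of type $\tF_\infty$.

\begin{lemma}[see \cite{Bie76,Geo08}]\label{lem:groups}
Each of the properties $\tF_n$ and $\FP_n$ holds for a group $G$ if and only if
it holds for a given subgroup of finite index, and if and only if it holds for
a given quotient of $G$ by a normal subgroup of type $\tF_\infty$.
\end{lemma}

Take the direct product of $n\geqslant 1$ free groups of rank two, and map it
to $\Z$ by sending the two basis elements of each factor to $1$. The kernel
$SB_n$ is the {\it Stallings-Bieri group}. In particular, $SB_1$ is free of
infinite rank.

\begin{theorem}[Stallings \cite{Sta63}, Bieri \cite{Bie76}]\label{thm:SB}
The group $SB_n$ is of type $\tF_{n-1}$ but not of type $\FP_n$.
\end{theorem}

\subsection{Restriction to the boundary surface}

For a 3-manifold $N$, let $\Ex(N)\subset\Mod(\partial N)$ be the subgroup of
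classes that extend over $N$. For a handlebody-knot $(S^3,V)$, put
\[ \G(V)=\Ex(V)\cap\Ex(E(V))\subset \Mod(\partial V). \]

\begin{lemma}\label{lem:boundary}
If $V$ has genus at least two, then $\MCG(S^3,V)$ is of type $\tF_n$
$($respectively $\FP_n)$ if and only if $\G(V)$ is.
\end{lemma}
\begin{proof}
The orientation-preserving subgroup $\MCG_+(S^3,V)$ has index at most two and
maps onto $\G(V)$. The group $\MCG(V~\rel~\partial V)$ is trivial, and the
identity component of the homeomorphism group of $\partial V$ is simply
connected. Hence the kernel is $\MCG(E(V)~\rel~\partial V)$. By
Hatcher-McCullough \cite{HM97}, the mapping class group relative to the
boundary of an irreducible connected 3-manifold with non-empty boundary has a
finite classifying space. Since $E(V)$ is irreducible,
Lemma \ref{lem:groups} applies.
\end{proof}

\subsection{Meridians and Dehn twists}

A {\it meridian} of a 3-manifold $N$ is a curve in $\partial N$ that bounds a
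disk in $N$. Twisting along the disk shows that $T_c\in\Ex(N)$ for every
meridian $c$. Likewise $T_cT_{c'}^{-1}\in\Ex(N)$ if $c$ and $c'$ cobound an
annulus in $N$. We need the following converse.

\begin{theorem}[McCullough {\cite[Theorem 1]{McC06}}]\label{thm:McC}
Suppose that a multitwist $\prod_i T_{c_i}^{m_i}$, with all $m_i\neq 0$,
belongs to $\Ex(N)$. Then each $c_i$ either bounds a disk in $N$, or cobounds
an annulus in $N$ with some $c_j$, $j\neq i$.
\end{theorem}

Let $N$ be irreducible with connected boundary. Cutting $N$ along disks bounded
by disjoint meridians gives a manifold $N'$. Each disk leaves two disks in
$\partial N'$, which we call its {\it scars}. A class $h\in\Mod(\partial N)$
that fixes each of these meridians and each of their sides induces a class
$h'\in\Mod(\partial N')$.

\begin{lemma}\label{lem:cap}
We have $h\in\Ex(N)$ if and only if $h'\in\Ex(N')$.
\end{lemma}
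\begin{proof}
Since $N$ is irreducible, an extension of $h$ can be isotoped to preserve the
disks, and it then induces an extension of $h'$. Conversely, an extension of
$h'$ can be adjusted in a collar so that it is the identity on the scars and
agrees with $h$ on the rest of $\partial N'$. It then glues to an extension
of $h$.
\end{proof}

\begin{lemma}\label{lem:wave}
Let $e$ and $e'$ be non-isotopic non-separating meridians of $N$ in minimal
position, and let $N'$ be $N$ cut along a disk bounded by $e$. Then $N'$ has a
meridian $\hat e$ which is either $e'$ itself, or the union of a subarc of $e'$
whose interior misses $e$ and an arc in the boundary of a scar. In particular,
if $N'$ is boundary-irreducible, then $e$ is the only non-separating meridian
of $N$ up to isotopy.
\end{lemma}
\begin{proof}
By irreducibility, we may choose disks bounded by $e$ and $e'$ that meet only
in arcs. Suppose that $e\cap e'=\emptyset$. If $e'$ bounded a disk in
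$\partial N'$, it would be trivial, parallel to $e$, or separating in
$\partial N$, according to the number of scars in that disk. So we can take
$\hat e=e'$.

Otherwise, an outermost subdisk of the disk bounded by $e'$ gives a subarc $w$
of $e'$ with both ends on one scar $e^+$. It closes up along $\partial e^+$ to
a loop $\hat e$ bounding a disk in $N'$. Suppose that $\hat e$ is inessential
in $\partial N'$. Then $w$ cuts off a disk from the complement of $e^+$. By
minimality this disk contains the other scar $e^-$, and every arc of
$e'\setminus e$ that starts on $e^-$ ends on $e^+$. Counting also the ends of
$w$, we find more endpoints on $e^+$ than on $e^-$. This is impossible, since
both numbers equal $\#(e\cap e')$.
\end{proof}

\section{The symmetry groups of handlebody-knots of genus two}\label{sec:two}

We use the characteristic submanifold in the following form. Part (2) is
\cite[Corollary 27.6]{Joh79}.

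\begin{theorem}[Jaco-Shalen \cite{JS79}, Johannson \cite{Joh79}]\label{thm:JSJ}
Let $N$ be an irreducible, boundary-irreducible $3$-manifold whose boundary is
a connected surface of genus at least two.
\begin{enumerate}
\item The characteristic submanifold $\mathcal X\subset N$ has frontier
consisting of essential annuli and tori. Each of its components is an
$I$-bundle meeting $\partial N$ in its horizontal boundary, or a Seifert
fibered space meeting $\partial N$ in fibered annuli. Every essential annulus
in $N$ is isotopic into $\mathcal X$. If it lies in an $I$-bundle over a
surface of negative Euler characteristic, it is isotopic to a vertical annulus.
\item The twists along essential annuli and tori generate a subgroup of finite
index in $\MCG(N)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:positive}
Let $(S^3,V)$ be a handlebody-knot of genus at least two with
boundary-irreducible exterior. Suppose that no component of the characteristic
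submanifold $\mathcal X$ of $E(V)$ is an $I$-bundle over a surface of Euler
characteristic at most $-2$. Then $\G(V)$ is virtually polycyclic, and
$\MCG(S^3,V)$ is of type $\tF_\infty$.
\end{proposition}
\begin{proof}
Put $\Sigma=\partial V$. Let $\G_1$ consist of the elements of $\G(V)$ that are
products of restrictions to $\Sigma$ of twists along essential annuli in
$E(V)$. By Theorem \ref{thm:JSJ}, the subgroup $\G_1$ has finite index, and its
elements are supported in $\mathcal X\cap\Sigma$. Let
$\Sigma_1,\ldots,\Sigma_m$ be the components of $\mathcal X\cap\Sigma$ that are
not annuli. Restriction gives a homomorphism
$\G_1\to\prod_j\PMod(\Sigma_j)$. Its kernel consists of multitwists about the
boundary of $\mathcal X\cap\Sigma$, so it is finitely generated abelian. It
therefore suffices to show that the image of $\G_1$ in each $\PMod(\Sigma_j)$
is virtually polycyclic.

The surface $\Sigma_j$ lies in the horizontal boundary of an $I$-bundle over a
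surface $S$ with $\chi(S)=-1$. This surface is not closed, because $S^3$
contains no closed non-orientable surface. There are three cases.

If $S$ is a pair of pants, then so is $\Sigma_j$, and $\PMod(\Sigma_j)$ is
trivial.

If $S$ is a one-holed torus, then so is $\Sigma_j$, and
$\PMod(\Sigma_j)\subset\mathrm{SL}_2(\Z)$ acts faithfully on $H_1(\Sigma_j)$.
An element of $\G_1$ extends to an orientation-preserving homeomorphism of
$S^3$ that preserves the oriented surface $\Sigma_j$. Hence it preserves the
Seifert form $\theta$ of $\Sigma_j$. Since $\theta-\theta^{\top}$ is the
intersection form, the matrix of $\theta+\theta^{\top}$ has even diagonal
entries and odd off-diagonal entries. Its determinant is therefore non-zero.
The special orthogonal group of a non-degenerate binary form is abelian. Thus
the image of $\G_1$ is an abelian subgroup of $\mathrm{SL}_2(\Z)$, and so is
virtually cyclic.

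Otherwise $S$ is a two-holed projective plane or a one-holed Klein bottle, and
$\Sigma_j$ is its orientation double cover. A twist along a vertical annulus
restricts to the lift of a Dehn twist of $S$. So the image of $\G_1$ is a
subgroup of a quotient of the mapping class group of the interior of $S$. The
mapping class groups of the projective plane and the Klein bottle are finite.
The fundamental groups of the projective plane, the M\"obius band and the Klein
bottle are polycyclic. By the Birman exact sequence, the mapping class group of
the interior of $S$ is virtually polycyclic.

The last assertion follows from Lemma \ref{lem:boundary}.
\end{proof}

\begin{theorem}\label{thm:two}
The symmetry group of every handlebody-knot of genus two is finitely presented.
If the handlebody-knot is irreducible, the group is of type $\tF_\infty$.
\end{theorem}
\begin{proof}
The reducible case is Koda's theorem \cite{Kod15}. An irreducible
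handlebody-knot of genus two has boundary-irreducible exterior by Tsukui
\cite{Tsu75}. If a component of the characteristic submanifold is an $I$-bundle
over $S$, its horizontal boundary is an incompressible subsurface of
$\partial V$. Hence $2\chi(S)\geqslant\chi(\partial V)=-2$, and
Proposition \ref{prop:positive} applies.
\end{proof}

\section{The symmetry groups of irreducible handlebody-knots of higher genus}
\label{sec:irreducible}

Fix integers $n\geqslant 1$ and $r\geqslant 0$, with $r\geqslant 1$ if $n$ is
even. The index $i$ runs over $1,\ldots,n$ and is read modulo $n$. The case
$n=1$, $r=0$ already contains the whole argument.

\subsection{The construction}

Let $K$ be the connected sum of two non-trivial knots. Thickening a decomposing
annulus, we write
\[ E(K)=Z_1\cup (R\times[0,2n-1])\cup Z_2 . \]
Here $R$ is an annulus with boundary circles $\partial_1$ and $\partial_2$, and
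$Z_k$ is the exterior of a non-trivial knot, attached along the meridional
annulus $\partial_k\times[0,2n-1]$. Put
\[ J_i=[2i-2,2i-1],\qquad R_i^-=R\times\{2i-2\},\qquad R_i^+=R\times\{2i-1\}. \]
Put $U_i=R\times[2i-1,2i]$ for $i<n$, and $U_n=N(K)$. Each $U_i$ is a solid
torus. Its boundary consists, in cyclic order, of $R_i^+$, an annulus in
$\partial Z_1$, $R_{i+1}^-$, and an annulus in $\partial Z_2$. Let $\alpha_i$
and $\beta_i$ be the cores of the annuli in $\partial Z_1$ and $\partial Z_2$,
respectively.

Choose disjoint disks $\Delta_3,\ldots,\Delta_{4+r}$ in the interior of $R$.
Join the center of the copy of $\Delta_3$ in $R_i^+$ to the center of the copy
of $\Delta_4$ in $R_{i+1}^-$ by an embedded arc that spirals around
$\partial U_i$. We require it to cross $\alpha_i$ three times and $\beta_i$
twice, always in the same direction. Push its interior into $U_i$, and let
$N_i\subset U_i$ be a regular neighborhood of the resulting arc that meets
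$\partial U_i$ in those two disks. The closure $V_i$ of $U_i\setminus N_i$ is a
handlebody of genus two. Let $b_i$ be the core of the annulus $N_i\cap V_i$.
The curves $\alpha_i,\beta_i,b_i$ cut $\partial V_i$ into two pairs of pants.

Next consider the disjoint solid cylinders
\begin{align*}
C_i&=(\Delta_3\times J_i)\cup N_i\cup(\Delta_4\times J_{i+1})
&&(1\leqslant i\leqslant n),\\
C_{n+k}&=\Delta_{4+k}\times J_1 &&(1\leqslant k\leqslant r).
\end{align*}
The end disks of $C_i$ lie on $\partial V_{i-1}$ and $\partial V_{i+1}$, and
those of $C_{n+k}$ lie on $\partial V_n$ and $\partial V_1$. In each $C_j$
choose a knotted arc joining the centers of the end disks, and thicken it to a
1-handle $H_j$ with meridian $d_j$. The closure $Y_j$ of $C_j\setminus H_j$ is
the exterior of a non-trivial knot. Define
\[ V=V_1\cup\cdots\cup V_n\cup H_1\cup\cdots\cup H_{n+r}. \]
This is connected by our assumption on $r$, and $\chi(V)=-2n-r$. So $V$ is a
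handlebody of genus $2n+r+1$. Put $\Sigma=\partial V$ and $E=E(V)$.

Let $S_1$ be $R$ minus the interiors of all the disks $\Delta_k$. For $i\neq1$,
let $S_i$ be $R$ minus the interiors of $\Delta_3$ and $\Delta_4$. Put
$P_i=S_i\times J_i$ and $S_i^\pm=P_i\cap R_i^\pm$. Then $E$ is obtained from
the products $P_i$ by attaching the {\it knot pieces}
$Z_1,Z_2,Y_1,\ldots,Y_{n+r}$ along all the annuli $\partial S_i\times J_i$.

The boundary torus of each knot piece $Z$ is divided into parallel essential
annuli, which lie alternately in $\bigcup_i P_i$ and in $\Sigma$. Let $\C_Z$ be
the set of cores of those that lie in $\Sigma$. Explicitly,
\[ \C_{Z_1}=\{\alpha_1,\ldots,\alpha_n\},\quad
\C_{Z_2}=\{\beta_1,\ldots,\beta_n\},\quad
\C_{Y_i}=\{b_i,d_i\},\quad \C_{Y_{n+k}}=\{d_{n+k}\}. \]
The union $\C$ of these sets cuts $\Sigma$ into copies of the $2n$ surfaces
$S_i^\pm$.

\subsection{Mapping classes that extend over the two sides}

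\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item The exterior $E$ is boundary-irreducible.
\item A curve in $\Sigma$ has non-cyclic centralizer in $\pi_1(E)$ if and only
if it is isotopic to a member of $\C$.
\item If $Z\neq Z'$, then no member of $\C_Z$ is freely homotopic in $E$ to a
member of $\C_{Z'}$.
\item Each $\pi_1(P_i)$ is its own normalizer in $\pi_1(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The attaching annuli are $\pi_1$-injective on both sides, so they give a graph
of groups decomposition of $\pi_1(E)$. In its Bass-Serre tree, each edge joins
a {\it product vertex} to a {\it knot vertex}. Since $\chi(S_i)<0$, no
non-trivial element of $\pi_1(S_i)$ preserves two boundary lines of the
universal cover of $S_i$. Hence
\begin{itemize}
\item[$(*)$] no non-trivial element fixes two edges at a product vertex.
\end{itemize}
It follows that $\pi_1(P_i)$ fixes exactly one vertex, which gives (4). It also
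follows that a non-trivial element fixes at most one knot vertex, which gives
(3). A member of $\C_Z$ is a non-trivial element of
$\pi_1(\partial Z)\cong\Z^2$, so its centralizer is not cyclic.

Let $c\subset\Sigma$ be a curve that is not isotopic to a member of $\C$, in
minimal position with $\C$. If $c$ misses $\C$, it is non-peripheral in some
$S_i^\pm$. It then fixes exactly one vertex, so its centralizer lies in the
free group $\pi_1(P_i)$ and is infinite cyclic.

Otherwise $c$ consists alternately of essential arcs in the surfaces $S_i^\pm$
and arcs crossing the annuli of $\Sigma\cap Z$, for knot pieces $Z$. A lift of
any one of these arcs to the universal cover of $E$ joins two different lifts
of attaching annuli. For the first kind, this holds because the arc is
essential. For the second kind, recall that $\partial Z$ is incompressible in
$Z$. So its lifts are planes divided into parallel strips, and the lifted arc
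runs across one strip. Thus $c$ translates an axis in the tree. Its centralizer
acts on this axis by translations, and the action is faithful by $(*)$. So the
centralizer is again infinite cyclic. This proves (2).

In every case the curve was non-trivial in $\pi_1(E)$, which proves (1).
\end{proof}

\begin{lemma}\label{lem:twistE}
A multitwist $\prod_{c\in\C}T_c^{m_c}$ belongs to $\Ex(E)$ if and only if
$\sum_{c\in\C_Z}m_c=0$ for every knot piece $Z$.
\end{lemma}
\begin{proof}
Any two members of $\C_Z$ cobound an annulus in $Z$. Multiplying by the twists
along these annuli, we can move the whole sum $\sum_{c\in\C_Z}m_c$ onto one
member of $\C_Z$. Having done so for every $Z$, we see from Theorem
\ref{thm:McC} and Lemma \ref{lem:tree} (1), (3) that the result extends over
$E$ only if it is trivial.
\end{proof}

\begin{lemma}\label{lem:twistV}
No non-trivial multitwist about $\alpha_i,\beta_i,b_i$ belongs to $\Ex(V_i)$.
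\end{lemma}
\begin{proof}
The disk across which we pushed the spiral arc gives a properly embedded disk
in $V_i$. Its algebraic intersection numbers with $\alpha_i$, $\beta_i$ and
$b_i$ have absolute values $3$, $2$ and $1$. These numbers depend only on the
classes of the curves in $H_1(V_i)$. So none of the three curves bounds a disk
in $V_i$, and no two cobound an annulus. Apply Theorem \ref{thm:McC}.
\end{proof}

\subsection{Computation of the symmetry groups}

Label the boundary components $\partial_1$, $\partial_2$, $\partial\Delta_3$,
$\partial\Delta_4,\ldots$ of $S_i$ by $1,2,3,4,\ldots$, and let
$\varphi\in\Mod(S_i)$. Capping off all boundary components except $1,2,3$ turns
$\varphi$ into a mapping class of a pair of pants. This is a product of powers
of the three boundary twists, whose exponents we call $k_1(\varphi)$,
$k_2(\varphi)$, $k_3(\varphi)$. Capping off all except $1,2,4$ gives exponents
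$l_1(\varphi)$, $l_2(\varphi)$, $l_4(\varphi)$ in the same way. Define a
homomorphism $\nu:\Mod(S_i)\to\Z$ by $\nu=k_1-l_1$.

Let $S$ be the four-holed sphere with boundary components $1,2,3,4$. All six
exponents factor through the capping map $\Mod(S_i)\to\Mod(S)$. Choose curves
$x,y\subset S$ meeting twice, where $x$ separates $\{1,3\}$ from $\{2,4\}$ and
$y$ separates $\{1,4\}$ from $\{2,3\}$. Then $\PMod(S)$ is the free group on
$T_x$ and $T_y$.

\begin{lemma}\label{lem:nu}
We have $k_2-l_2=-\nu$. The map $\nu$ factors through $\PMod(S)$, and
$\nu(T_x^{-1})=\nu(T_y)=1$.
\end{lemma}
\begin{proof}
Both $k_1-l_1$ and $k_2-l_2$ vanish on the four boundary twists. The curve $x$
becomes parallel to $2$ when $4$ is capped off, and parallel to $1$ when $3$ is
capped off. So $(k_1,k_2,l_1,l_2)=(0,1,1,0)$ for $T_x$. Similarly
$(k_1,k_2,l_1,l_2)=(1,0,0,1)$ for $T_y$. These six twists generate $\Mod(S)$.
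\end{proof}

By Lemma \ref{lem:tree} (2), the group $\G(V)$ permutes the isotopy classes of
the members of $\C$. Let $\G_0$ be the finite index subgroup that fixes each of
them and each of their sides. An element $h\in\G_0$ preserves each $S_i^\pm$,
and so determines classes $h_i^\pm\in\PMod(S_i)$.

\begin{lemma}\label{lem:topbottom}
For every $h\in\G_0$ we have $h_i^+=h_i^-$.
\end{lemma}
\begin{proof}
The two embeddings $S_i\to S_i^\pm\subset E$ are homotopic, and $h$ extends
over $E$. So the automorphisms of $\pi_1(S_i)=\pi_1(P_i)$ induced by $h_i^+$
and $h_i^-$ differ by conjugation by an element of $\pi_1(E)$. This element
normalizes $\pi_1(P_i)$, and hence lies in it by Lemma \ref{lem:tree} (4).
Since $\PMod(S_i)$ embeds in $\mathrm{Out}(\pi_1(S_i))$, the lemma follows.
\end{proof}

Define $\rho:\G_0\to\prod_i\PMod(S_i)$ by $\rho(h)=(h_1^+,\ldots,h_n^+)$.

\begin{lemma}\label{lem:image}
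The kernel of $\rho$ is finitely generated abelian. The image of $\rho$
consists of the tuples $(\varphi_1,\ldots,\varphi_n)$ with
$\sum_i\nu(\varphi_i)=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:topbottom}, the kernel consists of multitwists about $\C$.

Given a tuple, represent each $\varphi_i$ by a homeomorphism that is the
identity on $\partial S_i$. Extend the maps $\varphi_i\times\mathrm{id}$ of the
$P_i$ by the identity on the knot pieces. Let $\Phi\in\Ex(E)$ be the
restriction of this homeomorphism of $E$ to $\Sigma$. By Lemma
\ref{lem:topbottom}, the tuple lies in the image of $\rho$ if and only if some
class
\[ h=\Phi\prod_{c\in\C}T_c^{m_c} \]
extends over both $E$ and $V$.

By Lemma \ref{lem:twistE}, $h$ extends over $E$ if and only if
\begin{equation}\label{eq:E}
\sum_i m_{\alpha_i}=\sum_i m_{\beta_i}=0,\qquad m_{d_i}=-m_{b_i},\qquad
m_{d_{n+k}}=0 .
\end{equation}

Cutting $V$ along the disks bounded by the $d_j$ gives the handlebodies $V_i$.
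One pair of pants in $\partial V_i$ is $S_i^+$ with all boundary components
except $1,2,3$ capped off. The other is $S_{i+1}^-$ with all except $1,2,4$
capped off. Orient $R$ so that the $S_i^+$ agree with the orientation of
$\Sigma$; then the $S_i^-$ disagree with it. Thus $h$ induces a multitwist
about $\alpha_i,\beta_i,b_i$ on $\partial V_i$. By Lemmas \ref{lem:cap} and
\ref{lem:twistV}, $h$ extends over $V$ if and only if all its exponents vanish,
that is, for every $i$,
\begin{equation}\label{eq:V}
\begin{split}
m_{\alpha_i}+k_1(\varphi_i)-l_1(\varphi_{i+1})&=0,\\
m_{\beta_i}+k_2(\varphi_i)-l_2(\varphi_{i+1})&=0,\\
m_{b_i}+k_3(\varphi_i)-l_4(\varphi_{i+1})&=0.
\end{split}
\end{equation}

The equations \eqref{eq:V} determine $m_{\alpha_i}$, $m_{\beta_i}$ and
$m_{b_i}$. The exponents $m_{d_j}$ can then be chosen to satisfy the last two
conditions of \eqref{eq:E}. By Lemma \ref{lem:nu},
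\[ \sum_i m_{\alpha_i}=-\sum_i\nu(\varphi_i),\qquad
\sum_i m_{\beta_i}=\sum_i\nu(\varphi_i). \]
So \eqref{eq:E} and \eqref{eq:V} have a common solution exactly when
$\sum_i\nu(\varphi_i)=0$.
\end{proof}

\begin{theorem}\label{thm:length}
Let $n\geqslant 1$ and $g\geqslant 2n+1$, with $g\geqslant 2n+2$ if $n$ is
even. Then there is a handlebody-knot of genus $g$, with boundary-irreducible
exterior, whose symmetry group is of type $\tF_{n-1}$ but not of type $\FP_n$.
\end{theorem}
\begin{proof}
Take $r=g-2n-1$. The exterior is boundary-irreducible by Lemma \ref{lem:tree}.
Capping off gives a surjection $\prod_i\PMod(S_i)\to\PMod(S)^n$. By the Birman
exact sequence, its kernel is an iterated extension of finitely generated free
groups. By Lemmas \ref{lem:nu} and \ref{lem:image}, the image of $\rho$ is the
full preimage of $SB_n\subset\PMod(S)^n$, taken with respect to the basis
$T_x^{-1},T_y$. Hence $\G_0$ maps onto $SB_n$ with kernel of type $\tF_\infty$.
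Now apply Theorem \ref{thm:SB} and Lemmas \ref{lem:groups} and
\ref{lem:boundary}.
\end{proof}

\begin{example}
For $n=1$ and $r=0$, the handlebody-knot has genus three. Its exterior is the
product of a four-holed sphere and an interval, with three knot exteriors
attached. A finite index subgroup of its symmetry group maps onto the free
group $SB_1$ of infinite rank. Since the four-holed sphere has Euler
characteristic $-2$, the bound in Proposition \ref{prop:positive} is sharp.
\end{example}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For an integer $g\geqslant 1$, the following are equivalent.
\begin{enumerate}
\item Every handlebody-knot of genus $g$ has finitely presented symmetry group.
\item Every handlebody-knot of genus $g$ has finitely generated symmetry group.
\item $g\leqslant 2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). Theorem \ref{thm:length} with $n=1$ shows that (2)
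implies (3). Finally, (1) holds for $g=1$ because symmetry groups of knots are
finitely presented (see \cite{Kod15}), and for $g=2$ by Theorem \ref{thm:two}.
\end{proof}

\section{The symmetry groups of reducible handlebody-knots of higher genus}
\label{sec:reducible}

Call a 3-manifold {\it simple} if it is irreducible and boundary-irreducible
and contains no essential annulus or torus. If such a manifold $X$ has
connected boundary of genus at least two, then $\Ex(X)$ is finite by Theorem
\ref{thm:JSJ} (2).

\begin{theorem}[Myers \cite{Mye93}]\label{thm:Myers}
Let $J$ be a non-empty union of disjoint properly embedded arcs in a connected
$3$-manifold, meeting each sphere component of the boundary in at least two
points. Then $J$ is homotopic, relative to its endpoints, to a union of
disjoint arcs with simple exterior.
\end{theorem}

Fix $g\geqslant 3$. Applying Theorem \ref{thm:Myers} to $g-1$ arcs in a ball,
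we obtain a handlebody-knot $(S^3,V_0)$ of genus $g-1$ with simple exterior
$X$. Let $\gamma\subset\partial V_0$ be an arc from $p$ to $q$, and push its
interior slightly into $V_0$ to obtain an arc $\tau$. Let $V$ be the closure of
$V_0\setminus N(\tau)$. This is a reducible handlebody-knot of genus $g$. Its
exterior is $X$ with the 1-handle $N(\tau)$ attached, so it is atoroidal.

Let $e\subset\partial V$ be the meridian of this 1-handle. Let $\Lambda$
consist of the elements of $\Ex(V)$ that fix $e$ and its sides and induce the
trivial element of $\Mod(\partial V_0)$.

\begin{lemma}\label{lem:Lambda}
The group $\Lambda$ is finitely generated and has finite index in $\G(V)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:wave}, every element of $\G(V)$ fixes $e$. By Lemma
\ref{lem:cap}, those that also fix its sides map into the finite group
$\Ex(X)$, and the kernel of this map is $\Lambda$.

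Scharlemann \cite{Sch13} proved that the fundamental group of the space of
unknotted, properly embedded arcs in a handlebody is finitely generated. By
isotopy extension, this group maps onto the group of elements of $\Ex(V)$ that
fix $e$ and whose extension to $V_0$ is isotopic to the identity. The latter
group contains $\Lambda$ with index at most two.
\end{proof}

\begin{lemma}\label{lem:H2}
The vector space $H_2(\Lambda;\Q)$ is infinite-dimensional.
\end{lemma}
\begin{proof}
Choose disjoint meridian disks $D,D'$ of $V_0$ whose union does not separate.
Choose a curve $\lambda\subset\partial V_0$ that meets $D$ once and misses
$D'$, $p$ and $q$. Let $\varepsilon:H_1(V_0)\to\Z$ be the intersection number
with $D'$. It defines an infinite cyclic cover of $\partial V_0$, with deck
transformation $t$. The curve $\lambda$ lifts to closed curves
$\lambda_j=t^j\lambda_0$. Fix a lift of $\gamma$, with endpoints $\tilde p$ and
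$\tilde q$.

An element $h\in\Lambda$ extends to a homeomorphism of $V_0$ that fixes $\tau$
pointwise and whose restriction to $\partial V_0$ is isotopic to the identity.
So it acts on $\pi_1(\partial V_0,p)$ and $\pi_1(\partial V_0,q)$ by
conjugation by unique elements $u(h)$ and $v(h)$. The maps $u$ and $v$ are
homomorphisms. Since $\tau$ is fixed and $\pi_1(V_0)$ has trivial center, the
images of $u(h)$ and $v(h)$ in $\pi_1(V_0)$ correspond under change of base
point along $\tau$. In particular, $\varepsilon(u(h))=\varepsilon(v(h))$.

Let $h$ act on $A=\Z[t^{\pm1}]$ as multiplication by $t^{\varepsilon(u(h))}$.
Lift $u(h)$ and $v(h)$ to paths $\tilde u$ and $\tilde v$ starting at
$\tilde p$ and $\tilde q$. Using algebraic intersection numbers, put
\[ \xi(h)=\sum_j(\tilde u\cdot\lambda_j)\,t^j,\qquad
\eta(h)=\sum_j(\tilde v\cdot\lambda_j)\,t^j . \]
Because $\varepsilon\circ u=\varepsilon\circ v$, both $\xi$ and $\eta$ are
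1-cocycles of $\Lambda$ with values in the same module $A$. For each $k\in\Z$,
the pairing
\[ B_k\Bigl(\sum_j x_jt^j,\ \sum_j y_jt^j\Bigr)=\sum_j x_jy_{j+k} \]
is $\Lambda$-invariant. So the cup product gives a class
$\omega_k=B_k(\xi\cup\eta)\in H^2(\Lambda;\Z)$. Two commuting elements $h,h'$
define a class in $H_2(\Lambda;\Z)$. If they act trivially on $A$, the value of
$\omega_k$ on this class is
\begin{equation}\label{eq:cup}
B_k(\xi(h),\eta(h'))-B_k(\xi(h'),\eta(h)).
\end{equation}

Fix $m\in\Z$. Join two points lying just to the two sides of $\partial D$ by an
embedded arc in $\partial V_0\setminus\partial D$ whose intersection number
with $\partial D'$ is $m$. Carry this arc to $\gamma$ by an ambient isotopy of
$\partial V_0$, and let $c$ be the image of $\partial D$. Then $c$ misses
$\gamma$, so it is a meridian of $V$. Take parallel copies $c_p$ and $c_q$ on
the two sides of $c$, so that $p$ lies between $c$ and $c_p$, and $q$ lies
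between $c$ and $c_q$.

In $\partial V$, the curves $c,c_p,e$ bound a pair of pants. Since $c$ bounds a
disk in $V$, the curves $c_p$ and $e$ cobound an annulus in $V$. The same holds
for $c_q$. Hence
\[ h_p=T_cT_{c_p}^{-1}T_e\qquad\text{and}\qquad h_q=T_cT_{c_q}^{-1}T_e \]
belong to $\Lambda$. They commute, since the four curves are disjoint. On
$\partial V_0$, the element $h_p$ pushes $p$ around a loop parallel to $c$ and
is the identity near $q$, and symmetrically for $h_q$. So both act trivially on
$A$. By the choice of the arc, there is an integer $j$ such that
\[ \xi(h_p)=\pm t^j,\qquad \eta(h_q)=\pm t^{j+m},\qquad \xi(h_q)=\eta(h_p)=0 .\]
By \eqref{eq:cup}, the value of $\omega_k$ on the class defined by $h_p,h_q$ is
$\pm1$ if $k=m$, and $0$ otherwise. The classes obtained for the various $m$
are therefore linearly independent.
\end{proof}

Lemmas \ref{lem:groups}, \ref{lem:boundary}, \ref{lem:Lambda} and \ref{lem:H2}
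give the following.

\begin{theorem}\label{thm:reducible}
For every $g\geqslant 3$ there is a reducible, atoroidal handlebody-knot of
genus $g$ whose symmetry group is finitely generated but not of type $\FP_2$.
In particular, this group is not finitely presented.
\end{theorem}

\section{Goeritz groups and atoroidal handlebody-knots}\label{sec:goeritz}

The {\it Goeritz group} of a Heegaard splitting $M=V\cup_\Sigma W$ of genus at
least two is $\MCG_+(M,V)\cong\Ex(V)\cap\Ex(W)$.

Let $\Sigma$ be a closed oriented surface of genus $g\geqslant 4$, and let
$d,e\subset\Sigma$ be disjoint curves whose union does not separate. Let
$\Sigma_d$, $\Sigma_e$ and $F$ be the closed surfaces obtained by compressing
$\Sigma$ along $d$, along $e$, and along both. Thus $F$ has genus
$g-2\geqslant 2$ and contains two scars of $d$ and two scars of $e$. Let
$\mathcal N\subset\Mod(\Sigma)$ consist of the classes that fix $d$, $e$ and
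their sides, and that induce the trivial class on both $\Sigma_d$ and
$\Sigma_e$.

\begin{lemma}\label{lem:N}
The group $\mathcal N$ maps onto a free group of infinite rank.
\end{lemma}
\begin{proof}
Let $p\in F$ be the center of a scar of $d$, and $q\in F$ the center of a scar
of $e$. An element of $\mathcal N$ induces a mapping class of $(F,p,q)$ that
becomes trivial when either point is forgotten. By the Birman exact sequence,
the classes with this property form the point-pushing subgroup
\[ L=\ker\bigl(\pi_1(F\setminus\{p\},q)\to\pi_1(F,q)\bigr). \]
This is a non-trivial normal subgroup of infinite index in a finitely generated
free group, so it is free of infinite rank. It is generated by the conjugates
of a small loop around $p$, and hence by twists $T_c$, where $c$ bounds a disk
containing $p$ and $q$.

We can isotope such a disk, keeping $p$ and $q$ inside, so that it contains the
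two chosen scars and misses the other two. Then $c,d,e$ bound a pair of pants
in $\Sigma$. The curve $c$ is parallel to $e$ in $\Sigma_d$ and to $d$ in
$\Sigma_e$. So $T_cT_d^{-1}T_e^{-1}$ belongs to $\mathcal N$, and it maps to
$T_c\in L$. Hence $\mathcal N\to L$ is onto.
\end{proof}

For a handlebody $H$ and a curve $c\subset\partial H$, let $\delta(c,H)$ be the
distance in the curve graph of $\partial H$ from $c$ to the set of meridians of
$H$. The next lemma is a variant of a theorem of Namazi \cite{Nam07}.

\begin{lemma}\label{lem:far}
There is a constant $\delta_0\geqslant 3$, depending only on $g$, with the
following property. If $H$ has genus $g-1$ and
$\delta(c,H)\geqslant\delta_0$, then the stabilizer of $c$ in $\Ex(H)$ is
finite.
\end{lemma}
\begin{proof}
By Masur-Minsky \cite{MM99,MM04}, the curve graph is hyperbolic and the set of
meridians is quasiconvex, with constants depending only on the genus. So the
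set of meridians nearest to $c$ has diameter at most a constant $s=s(g)$. The
stabilizer preserves this set, so it fixes $c$ and moves a nearest meridian by
at most $s$. By Bowditch's acylindricity theorem \cite{Bow08}, only finitely
many mapping classes move each of two sufficiently distant vertices by at most
$s$, where the required distance depends only on $s$ and the genus.
\end{proof}

Minsky-Moriah-Schleimer \cite{MMS07} proved that, in every genus at least two,
there are knots in $S^3$ whose exteriors have Heegaard splittings of
arbitrarily large distance. Filling in the knot, we obtain
\begin{itemize}
\item[$(**)$] a Heegaard splitting $S^3=H\cup H'$ of genus $g-1$ and a
non-separating meridian $c$ of $H'$ with $\delta(c,H)\geqslant\delta_0$.
\end{itemize}
Any two non-separating curves are related by a homeomorphism. So we can choose
handlebodies $V'$ and $W'$, bounded by $\Sigma_d$ and $\Sigma_e$, with
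$\delta(e,V')\geqslant\delta_0$ and $\delta(d,W')\geqslant\delta_0$. Attach a
1-handle to $V'$ along the scars of $d$, and one to $W'$ along the scars of
$e$. This gives handlebodies $V$ and $W$ bounded by $\Sigma$.

\begin{lemma}\label{lem:unique}
Every element of $\Ex(V)\cap\Ex(W)$ fixes the isotopy classes of $d$ and $e$.
\end{lemma}
\begin{proof}
Let $d'$ and $e'$ be the images of $d$ and $e$. They are disjoint
non-separating meridians of $V$ and $W$. Realize all four curves as geodesics
of a hyperbolic metric on $\Sigma$. If $e'\neq e$, then Lemma \ref{lem:wave}
gives a meridian $\hat e\subset\Sigma_e$ of $W'$. If also $d'=d$, then $\hat e$
misses $d$, contrary to $\delta(d,W')\geqslant 3$. By symmetry, it remains to
rule out the case where both $d'\neq d$ and $e'\neq e$.

The curve $d$ meets $\hat e$ and cuts it into arcs. We regard these as arcs in
$F$ with endpoints on the scars of $d$. Let $\Gamma_d^+\subset F$ be the union
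of these arcs and the two scars of $d$. We claim that
$H_1(\Gamma_d^+;\Q)\to H_1(F;\Q)$ is onto. If not, then by duality
$F\setminus\Gamma_d^+$ contains a curve that is non-separating in $F$. It gives
a curve in $\Sigma_e$ disjoint from both $d$ and $\hat e$, contrary to
$\delta(d,W')\geqslant 3$.

By Lemma \ref{lem:wave}, all but at most one of our arcs are subarcs of $e'$
that miss $e$. Delete the exceptional arc, if there is one, and call the result
$\Gamma_d$. The image of $H_1(\Gamma_d;\Q)$ in $H_1(F;\Q)$ has codimension at
most one. Symmetrically, we obtain a set $\Gamma_e\subset F$ with the same
property, made of the scars of $e$ and subarcs of $d'$ that miss $d$.

Since $d'\cap e'=\emptyset$, the sets $\Gamma_d$ and $\Gamma_e$ are disjoint.
So their images in $H_1(F;\Q)$ are orthogonal for the intersection form. This
gives $2(2g-5)\leqslant 2g-4$, which is false for $g\geqslant 4$.
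\end{proof}

\begin{theorem}\label{thm:goeritz}
For every $g\geqslant 4$ there is a genus $g$ Heegaard splitting of a closed
orientable $3$-manifold whose Goeritz group is not finitely generated.
\end{theorem}
\begin{proof}
Consider the splitting $V\cup_\Sigma W$ above. By Lemma \ref{lem:unique}, a
finite index subgroup of its Goeritz group fixes $d$, $e$ and their sides. By
Lemmas \ref{lem:cap} and \ref{lem:far}, this subgroup has finite image in
$\Mod(\Sigma_d)\times\Mod(\Sigma_e)$. Every element of $\mathcal N$ extends
over $V$ and $W$ by Lemma \ref{lem:cap}, so the kernel is exactly $\mathcal N$.
Thus $\mathcal N$ has finite index in the Goeritz group, and
Lemma \ref{lem:N} completes the proof.
\end{proof}

The same group $\mathcal N$ occurs in the 3-sphere.

\begin{theorem}\label{thm:atoroidal}
For every $g\geqslant 4$ there is an atoroidal handlebody-knot of genus $g$
whose symmetry group is not finitely generated.
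\end{theorem}
\begin{proof}
Take $H$, $H'$ and $c$ as in $(**)$, and put $e=c$. Cut $H'$ along a disk
bounded by $e$. By Theorem \ref{thm:Myers}, the resulting handlebody contains a
properly embedded arc $\sigma$, with endpoints off the scars, whose exterior
$X$ is simple. Put $V=H\cup N(\sigma)$ and $\Sigma=\partial V$, and let $d$ be
the meridian of $N(\sigma)$. Then $V$ has genus $g$, and $E(V)$ is $X$ with a
1-handle of meridian $e$ attached. In particular, $(S^3,V)$ is atoroidal. We
have $\Sigma_d=\partial H$ and $\Sigma_e=\partial X$.

By Lemma \ref{lem:wave} applied to $E(V)$, every element of $\G(V)$ fixes $e$.
It therefore sends $d$ to a non-separating meridian of $V$ that misses $e$.
This meridian is isotopic to $d$, since otherwise Lemma \ref{lem:wave} would
give a meridian of $H$ that misses $e$. Both $\Ex(X)$ and the stabilizer of $e$
in $\Ex(H)$ are finite. As in the proof of Theorem \ref{thm:goeritz}, it
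follows that $\mathcal N$ is a subgroup of finite index in $\G(V)$. Now apply
Lemmas \ref{lem:N} and \ref{lem:boundary}.
\end{proof}

\end{document}
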